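\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\Lam}{\Lambda}
\newcommand{\lam}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\nm}[1]{\|#1\|}

\begin{document}
\title[Nori's problem in $SL_3(\bR)$]{A solution to Nori's problem for the block copy of $SL_2(\bR)$ in $SL_3(\bR)$}
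\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Zariski dense discrete subgroup of $SL_3(\bR)$ which contains a lattice of the upper left copy of $SL_2(\bR)$ is itself a lattice. This answers a question of Nori from 1983 for this pair of groups. The lattice of $SL_2(\bR)$ may be cocompact, and it is not assumed to be arithmetic. It follows that any subgroup of $SL_3(\bR)$ containing such a lattice is reducible, dense, or an arithmetic lattice. The proof compares two estimates for the growth of the group. It uses the dimension theory of stationary measures, an incidence estimate for points and lines, and equidistribution of horocycles.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Notation}
Throughout, $G=SL_3(\bR)$ and
$$H=\left\{\begin{pmatrix}h&0\\0&1\end{pmatrix}:h\in SL_2(\bR)\right\}.$$
We identify $H$ with $SL_2(\bR)$. The only proper nonzero $H$-invariant subspaces of $\bR^3$ are the line $\bR e_3$ and the plane $E=\bR e_1+\bR e_2$. The \textit{height} of $g\in G$ is $\hgt(g)=\nm{g}\,\nm{g^{-1}}$, where $\nm{\cdot}$ is the Euclidean operator norm. The \textit{growth exponent} of a discrete subgroup $\Ga<G$ is
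\begin{equation}\label{kappa}
\ka=\ka(\Ga)=\limsup_{R\to\infty}\frac{\log\#\{\ga\in\Ga:\hgt(\ga)\le R\}}{\log R}.
\end{equation}
It equals $2$ for a lattice of $G$ and $1$ for a lattice of $H$.

\subsection{Nori's problem}
In 1983 Nori asked for which subgroups of a semisimple Lie group the following holds: a Zariski dense discrete group which meets the subgroup in a lattice is a lattice in the ambient group (see \cite{CV}). For horospherical subgroups in higher rank the answer is positive, by work of Oh \cite{Oh1}, Benoist and Oh \cite{BO}, and Benoist and Miquel \cite{BM}. Chatterji and Venkataramana \cite{CV} gave positive answers for certain arithmetic lattices in semisimple subgroups of higher rank. For other pairs of groups, negative answers come from the combination theorems of Danciger, Gu\'eritaud and Kassel \cite{DGK}. We are concerned with the following case.

\begin{problem}[Nori's problem for $H<G$]\label{problem}
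Let $\Ga<G$ be discrete and Zariski dense, and suppose that $\Ga\cap H$ is a lattice in $H$. Must $\Ga$ be a lattice in $G$?
\end{problem}

Here $H$ has rank one, so its lattices are not superrigid, and a cocompact one has no nontrivial unipotent elements. The closest earlier result known to us is due to Dey and Hurtado \cite{DH}. They showed that a Zariski dense subgroup of $SL_3(\bZ)$ containing $SL_2(\bZ)$ acts minimally on the flag manifold, and they asked whether minimality forces a finitely generated discrete group to be a lattice. We answer problem~\ref{problem} for every lattice of $H$.

\begin{theorem}\label{main}
A Zariski dense discrete subgroup of $SL_3(\bR)$ which contains a lattice of $H$ is a lattice in $SL_3(\bR)$.
\end{theorem}

\subsection{Groups containing a lattice of $H$}
The next two statements are deduced from theorem~\ref{main} in \S\ref{consequences}.

\begin{corollary}\label{trichotomy}
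Let $\Lam$ be a lattice in $H$, and let $\Ga$ be any subgroup of $G$ which contains $\Lam$ and preserves neither $E$ nor $\bR e_3$. Then $\Ga$ is either dense in $G$ or an arithmetic lattice. If $\Lam$ is not arithmetic, then $\Ga$ is dense.
\end{corollary}

\begin{corollary}\label{generation}
Let $\Delta$ be a lattice in $G$, and let $\Lam<\Delta$ be a lattice in $H$. If $g\in\Delta$ preserves neither $E$ nor $\bR e_3$, then $\Lam$ and $g$ generate a subgroup of finite index in $\Delta$.
\end{corollary}

\subsection{Remarks}
\begin{enumerate}
\item The hypothesis leaves little room. A cocompact torsion free lattice of $H$ has small deformations which are discrete, Zariski dense and of infinite covolume \cite{Ba}. There are also Zariski dense discrete surface groups which meet $H$ in a Zariski dense subgroup of $H$ \cite{DDT}.
\item The proof goes as follows. If $\Ga$ is not a lattice, then $1<\ka\le 3/2$. We form products $u\lam v$, with $u,v\in\Ga$ and $\lam\in\Ga\cap H$, in which $\lam$ moves the attracting point of $v$ very close to the repelling line of $u$. Such a product has much smaller height than a typical one. The points and the lines each form a set of dimension about $\ka+1/2>3/2$, which is enough to produce the expected number of these near incidences. We show that few of the products coincide, and so obtain more elements of small height than \eqref{kappa} allows.
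\item The main outside ingredient is the dimension formula of Li, Pan and Xu \cite{LPX}. We also use Quint's results on growth \cite{Q1,Q2} and Orponen's theorem on radial projections \cite{Or}.
\item We prove nothing about the irreducible subgroup $SO(2,1)<G$. Its lattices have growth exponent $1/2$, which is too small for our argument.
\end{enumerate}

\section{Flags and growth}\label{flags}

Vectors are columns and covectors are rows. Points and lines of the projective plane are represented by unit vectors and unit covectors. The distance between two points, or between two lines, is $d(x,y)=\nm{x\wedge y}$. The distance from a point $x$ to a line $\xi$ is $|\xi x|$. A \textit{flag} is a pair $(p,\ell)$ with $\ell p=0$, and $g(p,\ell)=(gp,\ell g^{-1})$, up to normalization. Two flags $(p,\ell),(p',\ell')$ are \textit{transverse} if $\ell p'\ne0$ and $\ell'p\ne0$.

Write $g\in G$ as $k\diag(\sigma_1,\sigma_2,\sigma_3)k'$, with $k,k'\in SO(3)$ and $\sigma_1\ge\sigma_2\ge\sigma_3>0$, and put
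$$F(g)=(p(g),\ell(g))=(ke_1,e_3^tk^{-1}).$$
Then $\sigma_1=\nm g$ and $\sigma_3^{-1}=\sigma_1\sigma_2=\nm{g^{-1}}$, and
\begin{equation}\label{basic}
\begin{gathered}
\nm{\xi g}\ge\nm g\,|\xi p(g)|,\qquad \nm{g^{-1}x}\ge\nm{g^{-1}}\,|\ell(g)x|,\\
\nm{gx\wedge gy}\le\nm{g^{-1}}\,\nm{x\wedge y}.
\end{gathered}
\end{equation}
We call $\sigma_1/\sigma_2$ and $\sigma_2/\sigma_3$ the \textit{gaps} of $g$. We shall use the usual contraction property. Suppose that both gaps of $g_n$ tend to infinity, $F(g_n)\to f$ and $F(g_n^{-1})\to f'$. Then $g_n$ converges to the constant map $f$, uniformly on compact sets of flags transverse to $f'$. For fixed $h,h'\in G$, the sequence $hg_nh'$ is of the same kind, with limits $hf$ and $h'^{-1}f'$.

Let $\cO$ be the set of flags $(p,\ell)$ with $p\notin E$ and $\ell e_3\ne0$. Up to scalars, such a flag has the form $p=(x,1)$, $\ell=(a,1)$, where $x\in\bR^2$ is a column, $a\in\bR^2$ is a row and $ax=-1$. Let $a^\perp$ be a column of length $\nm a$ with $aa^\perp=0$. Then $x,a^\perp$ is a basis of determinant $\pm1$, and $\nm{h^{-1}a^\perp}=\nm{ah}$ for $h\in H$. It follows that $H$ acts freely on $\cO$, and that for $(p,\ell)$ in a compact subset of $\cO$
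\begin{equation}\label{proper}
\nm h\ll\nm{\ell h}+\nm{h^{-1}p}\qquad(h\in H).
\end{equation}
In particular the action is proper.

A Zariski dense subgroup $\Ga<G$ contains an element whose eigenvalues have distinct moduli \cite{Be}. After conjugating it in $\Ga$, we obtain such an element $\ga_0$ whose attracting and repelling flags $f^+,f^-$ lie in $\cO$.

The first lemma is known (compare \cite{Q2}), and we recall the argument.

\begin{lemma}\label{upper}
If $\Ga<G$ is discrete and is not a lattice, then $\ka\le3/2$.
\end{lemma}
\begin{proof}
Let $U$ be a compact neighborhood of the identity which is invariant under $SO(3)$ on both sides, and put $\phi(g\Ga)=\sum_{\ga}1_U(g\ga)$. The representation $L^2(G/\Ga)$ has no invariant vector. Hence the uniform bound on matrix coefficients of \cite{Oh2} gives $\langle g\phi,\phi\rangle\ll\hgt(g)^{-1/2+\eps}$ for every $\eps>0$. Integrate over $\{\hgt(g)\le CR\}$, a set of volume $\ll R^{2+\eps}$. If $C$ is large, every $\ga$ of height at most $R$ contributes $\operatorname{vol}(U)^2$ to the integral. So the number of such $\ga$ is $\ll R^{3/2+2\eps}$.
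\end{proof}

The next proof adapts an argument of Dal'bo, Otal and Peign\'e \cite{DOP}.

\begin{lemma}\label{lower}
If $\Ga<G$ is discrete, Zariski dense and contains a lattice $\Lam$ of $H$, then $\ka>1$.
\end{lemma}
\begin{proof}
For $\lam\in\Lam$ with $\nm\lam>1$, both gaps equal $\nm\lam$, and $F(\lam)$ lies on the circle $\{(p,\ell):p\in E,\ \ell e_3=0\}$. A flag in $\cO$ is transverse to all but two flags of this circle. Choose closed arcs $I,I'$ of the circle whose flags are transverse to $f^-$ and to $f^+$ respectively. Let $\Lam_0$ be the set of $\lam$ with $F(\lam)\in I$ and $F(\lam^{-1})\in I'$. By the lattice point count in bisectors \cite{GO}, $\Lam_0$ has $\gg R$ elements of height at most $R$, for large $R$. Hence $\sum_{\Lam_0}\hgt(\lam)^{-1}=\infty$.

Let $B\subset\cO$ be a closed ball around $f^+$, so small that its flags are transverse to those of $I'$ and its $\Lam$-translates are disjoint. After removing finitely many elements from $\Lam_0$, the sets $\lam B$, $\lam\in\Lam_0$, lie in one compact set of flags transverse to $f^-$. So for a large $N$ the sets $\ga_0^N\lam B$ are disjoint subsets of $B$. Consequently, different words of the same length in the elements $\ga_0^N\lam$ are different elements of $\Ga$.

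Choose a finite set $\Lam_1\subset\Lam_0$ and $\theta>1$ with $A=\sum_{\Lam_1}\hgt(\ga_0^N\lam)^{-\theta}>1$. The height is submultiplicative, so $\sum_\Ga\hgt(\ga)^{-\theta}\ge A^n$ for all $n$. Thus $\ka\ge\theta$.
\end{proof}

\section{Schottky sets}\label{schottky}

In this section $\Ga<G$ is discrete and Zariski dense. Let $B^+,B^-$ be nonempty compact sets of flags, such that every flag of $B^+$ is transverse to every flag of $B^-$. We denote by $\cP^\pm$ and $\cL^\pm$ the sets of points and of lines of the flags in $B^\pm$.

\begin{definition}\label{def schottky}
A finite set $S\subset\Ga$ is \textit{$\eta$-Schottky at scale $T$} if:
\begin{enumerate}
\item $sB^+\subset B^+$ and $s^{-1}B^-\subset B^-$ for $s\in S$.
\item For $s\in S$ we have $\nm{s^{\pm1}}\le e^{(1+\eta)T}$, and
$$\nm{sp},\ \nm{\ell s^{-1}},\ \nm{s^{-1}p'},\ \nm{\ell's}\ \ge\ e^{(1-\eta)T}$$
for all $(p,\ell)\in B^+$ and $(p',\ell')\in B^-$.
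\item $|S|\ge e^{(2\ka-\eta)T}$, and different words in $S$ of the same length are different elements of $\Ga$.
\item $S$ generates a Zariski dense subgroup.
\end{enumerate}
\end{definition}

The definition is symmetric. The set $S^{-1}$ satisfies it with $B^+$ and $B^-$ exchanged. The transposed set $S^t$ satisfies it in the group $\Ga^t$, which has the same exponent $\ka$, with the transposes of $B^-$ and $B^+$ in place of $B^+$ and $B^-$.

\begin{lemma}\label{existence}
Let $B^\pm$ be closed balls around $f^\pm$, transverse to each other, and let $0<\eta<1/10$. Then $\Ga$ contains an $\eta$-Schottky set at some scale $T>0$.
\end{lemma}
\begin{proof}
Quint \cite{Q1} proved that the growth indicator $\psi_\Ga$ is concave on the positive Weyl chamber, and that $\ka$ is the supremum of $\psi_\Ga(y)/(y_1-y_3)$. The function $\psi_\Ga$ is also invariant under $y\mapsto(-y_3,-y_2,-y_1)$, so $\psi_\Ga(1,0,-1)=2\ka$. Therefore there are arbitrarily large $T$ for which at least $e^{(2\ka-\eta/2)T}$ elements $g\in\Ga$ satisfy
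$$\big|\log\nm{g^{\pm1}}-T\big|\le\eta T/2 .$$
The gaps of these elements tend to infinity with $T$. We modify this set in three steps. Implied constants do not depend on $T$.

The first step follows \cite{AMS}. Any flag can be moved by $\Ga$ to a flag transverse to $f^-$, and then by a power of $\ga_0$ into the interior of $B^+$. The same holds for $B^-$. By compactness and the contraction property, there is a finite subset of $\Ga$ with the following property. For every $g$ with large gaps, it contains $h,h'$ such that $s=hgh'$ satisfies (1), $F(s)\in B^+$ and $F(s^{-1})\in B^-$. By \eqref{basic},
\begin{equation}\label{adapted}
\nm{sp},\ \nm{\ell's}\gg\nm s,\qquad\nm{\ell s^{-1}},\ \nm{s^{-1}p'}\gg\nm{s^{-1}}
\end{equation}
for flags as in (2). We replace each $g$ by such an $s$. Keeping a proportion $\gg T^{-2}$ of them, we may assume that $\nm s$ and $\nm{s^{-1}}$ each vary by a factor of at most $2$.

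Secondly, suppose that $sf=s'f'$ with $f,f'\in B^+$. Choose rotations $k,k_0$ which take the standard flag to $f$ and to $sf$. Then $k_0^{-1}sk=bn$, with $b$ diagonal and $n$ upper unipotent. By \eqref{adapted}, $|b_{ii}|\asymp\sigma_i(s)$. The first row of $bn$ and the last column of $n^{-1}b^{-1}$ now show that $n$ is bounded. The same applies to $s'$, with the same $k_0$, so $s^{-1}s'$ is bounded. As $\Ga$ is discrete, each set $sB^+$ meets only $O(1)$ others. Keeping a fixed proportion of the elements, we make these sets disjoint. For large $T$ we now have (1), (2) and (3).

Finally, let $\Sigma$ be the semigroup of elements of $\Ga$ which satisfy (1). If $\ga f^+$ is transverse to $f^-$, then $\Sigma$ contains $\ga_0^N$ and $\ga_0^N\ga\ga_0^N$ for large $N$. The Zariski closure of $\Sigma$ is a group, so it is $G$. By Burnside's theorem there is a nonzero polynomial function $Q$ on $G\times G$ such that $\operatorname{Ad}g_1$ and $\operatorname{Ad}g_2$ generate the algebra $\operatorname{End}(\mathfrak{sl}_3)$ whenever $Q(g_1,g_2)\neq0$. The functions $(w_1,w_2)\mapsto Q(s_1w_1,s_2w_2)$ are nonzero and lie in one finite dimensional space. Hence there is a fixed finite subset of $\Sigma\times\Sigma$ on which none of them vanishes identically.

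Replace two of our elements $s_1,s_2$ by $s_1w_1,s_2w_2$, where $(w_1,w_2)$ is in this subset and $Q(s_1w_1,s_2w_2)\ne0$. The images of $B^+$ stay disjoint, and norms change by bounded factors. The group generated is now infinite and irreducible on $\mathfrak{sl}_3$, which gives (4).
\end{proof}

Let $S$ be $\eta$-Schottky at scale $T$, let $g$ be a word of length $n$ in $S$, and put $t=nT$. The inequalities of definition~\ref{def schottky}(2) hold for $g$, with $t$ in place of $T$. By \eqref{basic}, if $x\in g\cP^+$ then $\nm{gy\wedge x}\le e^{2\eta t}$ for every unit vector $y$. Hence
\begin{equation}\label{diam}
\operatorname{diam}\big(g\cP^+\cup\{p(g)\}\big)\le e^{-(1-3\eta)t},
\end{equation}
and for every unit covector $\xi$ and every $x\in g\cP^+$
\begin{equation}\label{above}
\nm{\xi g}\le e^{(1+\eta)t}|\xi x|+e^{2\eta t}.
\end{equation}
The line $\ell$ of a flag in $gB^+$ satisfies $\nm{\ell g}\le e^{-(1-\eta)t}$. Also $\nm{\xi\wedge\ell}\le\nm g\,\nm{\xi g\wedge\ell g}$. Therefore
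\begin{equation}\label{below}
\nm{\xi g}\ge e^{-2\eta t}\,d(\xi,\cL^+).
\end{equation}
For an infinite sequence $s_1,s_2,\dots$ in $S$, the sets $s_1\cdots s_nB^+$ shrink to a single flag, by \eqref{diam} and its analogue for lines. We call it the \textit{limit flag} of the sequence, and we call its point the \textit{limit point}.

\section{A dimension estimate}\label{dimension}

In this section $\Ga$ is discrete and Zariski dense, and $1<\ka\le3/2$. We fix $\eps>0$, small in terms of $\ka$, and an $\eps^2$-Schottky set $S$ at scale $T$. The integer $n$ tends to infinity and $t=nT$.

We write $A\lesssim B$ if $A\le e^{C\eps t}B$ for all large $n$, and $A\approx B$ if $A\lesssim B\lesssim A$. Here and below, $C$ denotes constants which do not depend on $\eps$, $S$ or $n$. Constants implied by $\ll$ may depend on $\eps$ and $S$, but not on $n$. By \eqref{kappa},
\begin{equation}\label{count}
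\#\{g\in\Ga:\hgt(g)\lesssim R\}\lesssim R^\ka\qquad(1\le R\le e^{5t}).
\end{equation}

Let $(s_i)_{i\in\bZ}$ be independent and uniformly distributed in $S$. Let $x_i$ be the limit point of $s_{i+1},s_{i+2},\dots$, and let $z_i$ be the limit point of $s_i^{-1},s_{i-1}^{-1},\dots$. These two points are independent. Their laws $\nu$ and $\check\nu$ are the stationary measures of $S$ and $S^{-1}$, and they are supported on the disjoint compact sets $\cP^+$ and $\cP^-$. The \textit{Furstenberg entropy} of $\nu$ is
$$h_F=\frac1{|S|}\sum_{s\in S}\int\log\frac{d(s\nu)}{d\nu}\,d(s\nu).$$
We shall use the following two theorems.

\begin{theorem}[Rapaport \cite{Ra}; Li, Pan and Xu \cite{LPX}]\label{LPX}
Consider a finitely supported probability measure on $G$ whose support generates a discrete Zariski dense subgroup. Let $l_1>l_2>l_3$ be its Lyapunov exponents, and let $\nu$ be its stationary measure on the projective plane. Then $\nu$ is exact dimensional. If its Furstenberg entropy satisfies $h_F\ge l_1-l_2$, then
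$$\dim\nu\ge\min\Big\{2,\ 1+\frac{h_F-(l_1-l_2)}{l_1-l_3}\Big\}.$$
\end{theorem}

This is the lower bound in the equality of Hausdorff and Lyapunov dimensions. It is proved in \cite{LPX} under exponential separation, which holds in a discrete group.

\begin{theorem}[Orponen \cite{Or}]\label{radial}
Let $\mu$ be a compactly supported measure on the plane with finite $\sigma$-energy, for some $\sigma>1$. Consider the points outside its support from which the radial projection of $\mu$ is not absolutely continuous. They form a set of Hausdorff dimension at most $2-\sigma$.
\end{theorem}

The next lemma passes from almost every projection to all strips. Its proof follows the idea of the local entropy averages of Hochman and Shmerkin \cite{HS}.

\begin{lemma}\label{boxes}
Suppose that $\delta=\dim\nu>1$ and $\dim\check\nu>1$, and let $c>0$. For large $n$ there is a Borel set $X$ with $\nu(X)\ge1-\eps$ such that $\nu_0=\nu|_X$ satisfies:
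\begin{enumerate}
\item $\nu_0(B(y,\varrho))\ll\varrho^{\delta-\eps}$ for all $y$ and all $\varrho>0$.
\item If $e^{-2t}\le w\le\varrho\le1$ and $d(\xi,\cL^+)\ge c$, then for all $y$
$$\nu_0\{x\in B(y,\varrho):|\xi x|\le w\}\lesssim\varrho^{\delta-1}w .$$
\end{enumerate}
\end{lemma}
\begin{proof}
The measure $\nu$ is a countable sum of measures of finite $\sigma$-energy, for some $\sigma>1$. By theorem~\ref{radial}, its radial projection from $\check\nu$-almost every point is absolutely continuous. Put $m=\lceil\eps n\rceil$ and $t_1=mT$. By exact dimensionality and the maximal inequality, there is $K$, independent of $n$, for which the following event $\Omega$ has probability at least $1-\eps/2$:
\begin{itemize}
\item $\nu(B(x_0,r))\le Kr^{\delta-\eps}$ for all $r>0$;
\item for $1\le j\le2/\eps$ and all $r>0$, the $r$-neighborhood of the line through $x_{jm}$ and $z_{jm}$ has $\nu$-measure at most $Kr$.
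\end{itemize}
Let $X$ be the set of $x$ for which the conditional probability of $\Omega$, given $x_0=x$, is at least $1/2$. Then $\nu(X)\ge1-\eps$, and $\nu_0(A)$ is at most twice the probability of $\Omega\cap\{x_0\in A\}$. This gives (1).

For (2), let $j_0\ge1$ be minimal with $e^{-j_0t_1}\le\varrho$, and let $j_1$ be maximal with $e^{-j_1t_1}\ge w$. Then $j_1\le2/\eps$ and
\begin{equation}\label{rounding}
e^{-(j_1-j_0)t_1}\le e^{2t_1}w/\varrho .
\end{equation}
If $j_1\le j_0$, then (2) follows from (1), so assume $j_1>j_0$. Put
$$b_j=s_{(j-1)m+1}\cdots s_{jm},\qquad g_j=b_1\cdots b_j,\qquad\xi_j=\xi g_j,\qquad Q=e^{\eps t_1}.$$

Suppose that $\Omega$ holds, $x_0\in B(y,\varrho)$ and $|\xi x_0|\le w$. By \eqref{above} and \eqref{below}, $Q^{-C}\le\nm{\xi_j}\le Q^C$ for $j\le j_1$. For $j_0\le j<j_1$ we have
$$|\xi_jx_{jm}|\le\nm{g_j}w\le Q^Ce^{-t_1},\qquad
|\xi_jz_{jm}|=\frac{|\xi_{j-1}z_{(j-1)m}|}{\nm{b_j^{-1}z_{(j-1)m}}}\le Q^Ce^{-t_1}.$$
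Take $r=Q^{C_1}e^{-t_1}$ with a large absolute constant $C_1$. By \eqref{diam}, the strip
$$T_j=\{x:|\xi_jx|\le r\nm{\xi_j}\}$$
contains $z_{jm}$ and the whole set $b_{j+1}\cP^+$, which includes $x_{jm}$. Since $d(x_{jm},z_{jm})\gg1$, this strip lies in an $O(r)$-neighborhood of the line through these two points. So for a constant $K'$ independent of $n$, the event
$$A_j=\{\nu(T_j)\le K'r\ \text{ and }\ b_{j+1}\cP^+\subset T_j\}$$
occurs. By \eqref{diam}, the event $A=\{g_{j_0}\cP^+\subset B(y,Q^{C_1}\varrho)\}$ occurs as well.

We bound the probability that all these events occur. We may assume that $B(y,\varrho)$ contains a point satisfying the first condition of $\Omega$. Then $A$ has probability at most $\nu(B(y,Q^{C_1}\varrho))\lesssim\varrho^\delta$, and it depends only on $b_1,\dots,b_{j_0}$. The strip $T_j$ depends only on $b_1,\dots,b_j$, and $A_j$ only on $b_1,\dots,b_{j+1}$. Given $b_1,\dots,b_j$, the event $A_j$ has probability at most $K'r$, because it implies $x_{jm}\in T_j$. The probability in question is therefore $\lesssim\varrho^\delta(K'r)^{j_1-j_0}$. As $Q^{2C_1/\eps}=e^{2C_1t_1}\lesssim1$, (2) follows from \eqref{rounding}.
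\end{proof}

For a unit vector $z$ put
$$V(z)=\{v\in\Ga:\ \nm v\approx\nm{v^{-1}}\approx e^t,\ \ \nm{vz}\lesssim e^{-t}\}.$$
The constants in this definition may be any fixed ones. The constants in the next lemma depend on them.

\begin{lemma}[Coincidences]\label{coincidence}\quad
\begin{enumerate}
\item $|V(z)|\lesssim e^t$.
\item Let $v,v'\in V(z)$, $q=vz/\nm{vz}$ and $g=vv'^{-1}$. Then
$$\nm g\approx\nm{g^{-1}}\lesssim e^t,\qquad|\ell(g)q|\lesssim\nm g^{-1},\qquad d(p(g),p(v))\lesssim\nm g^{-1}.$$
\end{enumerate}
\end{lemma}
\begin{proof}
The inequalities which define $V(z)$ are stable under left multiplication by a bounded set. So $|V(z)|$ is bounded by a multiple of the volume of a subset of $G$ defined by inequalities of the same form. In the coordinates $k\diag(\sigma_i)k'$, the diagonal part contributes $\lesssim e^{4t}$. The first two coordinates of $k'z$ must be $\lesssim e^{-2t}$ and $\lesssim e^{-t}$, which contributes $\lesssim e^{-3t}$. This proves (1).

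For (2), write $(p,\ell)=F(v)$ and $q'=v'z/\nm{v'z}$. Then $gq'=\alpha q$ with $\alpha\approx1$. We have $\nm{v^{-1}q}\approx e^t$, and the middle singular value of $v$ is $\approx1$. Hence $|\ell q|\gtrsim1$, and likewise $|\ell(v')q'|\gtrsim1$. Moreover
\begin{equation}\label{three}
\begin{gathered}
\nm{\ell g}\le\nm{\ell v}\,\nm{v'^{-1}}\lesssim1,\\
\nm{g^{-1}p}\le\nm{v'}\,\nm{v^{-1}p}\lesssim1,\qquad\nm{g^{-1}q}\lesssim1 .
\end{gathered}
\end{equation}

For a unit vector $y$ we have $\nm{gy\wedge q}\lesssim\nm{g^{-1}}$ by \eqref{basic}, and $|\ell gy|\lesssim1$. As $|\ell q|\gtrsim1$, it follows that $\nm g\lesssim\nm{g^{-1}}$. The reverse inequality holds by symmetry. Next, $y=\beta q'+y'$ with $\ell(v')y'=0$ and $|\beta|,\nm{y'}\lesssim1$. Then $\nm{v'^{-1}y'}\lesssim1$, and so $\nm{gy}\lesssim e^t$.

Put $r=\nm g^{-1}$. By \eqref{basic} and \eqref{three}, the numbers $|\ell p(g)|$, $|\ell(g)p|$ and $|\ell(g)q|$ are all $\lesssim r$. Let $p_1$ be a unit vector in $\ker\ell$ orthogonal to $p$. The basis $p,q,p_1$ has determinant $\gtrsim1$ in absolute value. Write $p(g)=\alpha_1p+\alpha_2q+\alpha_3p_1$. Applying $\ell$ gives $|\alpha_2|\lesssim r$. If $r\le e^{-C\eps t}$ with $C$ large, then $|\ell(g)p_1|\gtrsim1$, and applying $\ell(g)$ gives $|\alpha_3|\lesssim r$. So $d(p(g),p)\lesssim r$. For larger $r$ this is trivial.
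\end{proof}

We can now estimate the dimension. The point is that $S$ has almost the same growth as $\Ga$, so that $\Ga$ has too few elements to produce many coincidences. Put
$$D=\ka+\tfrac12,\qquad\text{so that}\quad\tfrac32<D\le2 .$$

\begin{theorem}\label{dim}
We have $\dim\nu\ge D-C\eps$. Consequently, for $c>0$ and large $n$, there is a restriction $\nu_0$ of $\nu$, of mass at least $1-\eps$, such that
\begin{equation}\label{ball}
\nu_0(B(y,\varrho))\ll\varrho^{D-C\eps}\qquad(\varrho>0),
\end{equation}
\begin{equation}\label{box}
\nu_0\{x\in B(y,\varrho):|\xi x|\le w\}\lesssim\varrho^{D-1}w,
\end{equation}
where in \eqref{box} we assume $e^{-2t}\le w\le\varrho\le1$ and $d(\xi,\cL^+)\ge c$.
\end{theorem}
\begin{proof}
By definition~\ref{def schottky}(2), $l_1-l_2=(1+O(\eps))T$ and $l_1-l_3=(2+O(\eps))T$, with absolute constants. Let $v=s_1\cdots s_n$. It is uniformly distributed on $|S|^n$ elements. The conditional law of $x_0$ given $v$ is $v\nu$, so the mutual information of $v$ and $x_0$ equals $nh_F$. Since $x_0=vx_n/\nm{vx_n}$, we have $v^{-1}\in V(x_0)$. Hence
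\begin{equation}\label{entropy}
nh_F\ge(2\ka-\eps)t-\bE\log|V(x_0)| .
\end{equation}
Lemma~\ref{coincidence}(1) gives $h_F\ge(2\ka-1-C\eps)T$. By theorem~\ref{LPX}, $\delta=\dim\nu\ge\ka-C\eps>1$. The same holds for $\check\delta=\dim\check\nu$. Thus lemma~\ref{boxes} applies to $S$ and to $S^{-1}$. Denote the resulting sets by $X$ and $\check X$.

We now improve the bound on $|V(x_0)|$. Apply lemma~\ref{coincidence}(2) to the element $v^{-1}$. Here $q=x_n$, and $p(v^{-1})$ is at distance $\lesssim e^{-t}$ from $z_n$, by \eqref{diam}. So $|V(x_0)|$ is at most the number of $g\in\Ga$ such that
$$\nm g\approx\nm{g^{-1}}\lesssim e^t,\qquad|\ell(g)x_n|\le r_g,\qquad d(p(g),z_n)\le r_g,$$
where $r_g=e^{C\eps t}/\nm g$.

Let $A$ be the event $\{x_n\in X,\ z_n\in\check X\}$. For a given $g$, the probability that $A$ and the last two conditions hold is $\lesssim\nm g^{-1-\check\delta}$. This is trivial if $r_g$ is not small. If $r_g$ is small and the probability is not zero, then $\ell(g)$ passes close to $\cP^-$. By transversality it is then at a definite distance from $\cL^+$, and the bound follows from lemma~\ref{boxes} and the independence of $x_n$ and $z_n$.

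Summing over dyadic ranges of $\nm g$ and using \eqref{count}, we get
$$\bE\big(1_A|V(x_0)|\big)\lesssim e^{\sigma t},\qquad\sigma=\max\{0,\,2\ka-1-\check\delta\}.$$
The complement of $A$ has probability at most $2\eps$. By Jensen's inequality and lemma~\ref{coincidence}(1), $\bE\log|V(x_0)|\le(\sigma+C\eps)t$. Now \eqref{entropy} and theorem~\ref{LPX} give
$$\delta\ge\frac{2\ka+1-\sigma}2-C\eps=\min\Big\{D,\ 1+\frac{\check\delta}2\Big\}-C\eps .$$
The same holds with $\delta$ and $\check\delta$ exchanged. Since $D\le2$, the smaller of the two is at least $D-2C\eps$. The remaining assertions follow from lemma~\ref{boxes}.
\end{proof}

\section{Orbits of a lattice in the plane}\label{plane}

Let $\Lam$ be a lattice in $H$. It acts on row vectors $a\in\bR^2$ from the right. We need an effective form of the duality between this action and the horocycle flow, which was used by Ledrappier \cite{Le} to study such orbits. The lemma below is standard. We include the derivation in order to have the exact form that we need.

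For each cusp of $H/\Lam$ choose a nonzero column vector fixed by the corresponding unipotent elements of $\Lam$. Let $\mathcal V$ be the union of the $\Lam$-orbits of these vectors. It is empty if $\Lam$ is cocompact. The set $\mathcal V$ is bounded away from zero and has $O(R^2)$ elements of length at most $R$.

\begin{lemma}\label{horocycle}
There are $c_0>0$, $c_1,c_2\in(0,1/4)$ and an integer $k$, depending only on $\Lam$, with the following property. Let $Z\subset\bR^2\setminus\{0\}$ be compact and let $L$ be large. There are measurable weights $0\le\theta(a,\lam)\ll1$, for $a\in Z$ and $\lam\in\Lam$, such that:
\begin{enumerate}
\item If $\theta(a,\lam)\ne0$ and $a\lam\in Z$, then $\nm\lam\asymp L$.
\item Call $a$ \emph{exceptional} if $|ay|\le L^{-1/2-c_1}$ for some $y\in\mathcal V$ with $\nm y\le L^{1/2}$. If $a\in Z$ is not exceptional, then for every smooth $\phi$ supported in $Z$,
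$$\frac1L\sum_{\lam\in\Lam}\theta(a,\lam)\phi(a\lam)=c_0\int\phi(b)\,db+O\big(L^{-c_2}\nm\phi_{C^k}\big).$$
\end{enumerate}
\end{lemma}
\begin{proof}
Let $n_s=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$. Choose $h_a\in H$ with bottom row $a$, depending smoothly on $a\ne0$. Every element of $H$ is uniquely of the form $n_sh_b$, and $ds\,db$ is a Haar measure. Define $s(a,\lam)$ by $h_a\lam=n_{s(a,\lam)}h_{a\lam}$. Fix a smooth $\chi\ge0$, supported in $(1,2)$ and of integral one, and put
$$\theta(a,\lam)=\int\chi(s/L)\,\chi\big(s+s(a,\lam)\big)\,ds .$$
If this is nonzero then $|s(a,\lam)|\asymp L$, which gives (1).

Let $\bar\phi$ be the function on $H/\Lam$ obtained by summing $n_sh_b\mapsto\chi(s)\phi(b)$ over $\Lam$. Its mean is $c_0\int\phi$. With $d_L=\diag(L^{-1/2},L^{1/2})$, the left hand side of (2) equals
\begin{equation}\label{translate}
\int\chi(s)\,\bar\phi\big(d_L^{-1}n_s\,d_Lh_a\Lam\big)\,ds .
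\end{equation}
Since $a$ is not exceptional, $\nm{d_Lh_ay}\ge L^{-c_1}$ for all $y\in\mathcal V$. Hence the map $h\mapsto hd_Lh_a\Lam$ has multiplicity $O(L^{2c_1})$ on any fixed compact subset of $H$.

We use the thickening argument of Margulis, as in \cite{KM}. Replace $n_s$ in \eqref{translate} by $qn_s$, and average smoothly over lower triangular matrices $q$ within distance $r$ of the identity. Conjugation by $d_L^{-1}$ does not expand such matrices, so the error is $O(r\nm\phi_{C^1})$. The average is a matrix coefficient of $d_L^{-1}$ between $\bar\phi$ and a probability density whose Sobolev norm is $O(L^{2c_1}r^{-C})$. By exponential mixing, it differs from $c_0\int\phi$ by $O(L^{2c_1-c}r^{-C}\nm\phi_{C^k})$, where $c>0$ and $k$ depend only on $\Lam$. Take $c_1$ small, and take $r$ to be a small negative power of $L$.
\end{proof}

\section{Counting products}\label{products}

\begin{proof}[Proof of theorem~\ref{main}]
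Let $\Lam<\Ga$ be a lattice of $H$, and assume that $\Ga$ is not a lattice in $G$. By lemmas~\ref{upper} and~\ref{lower}, $1<\ka\le3/2$.

In this proof we use the affine coordinates of \S\ref{flags}. We identify $x\in\bR^2$ with the point $(x,1)$, and a row $a$ with the line $(a,1)$. Then $x$ lies on $a$ if $ax+1=0$, and $(a,1)\lam=(a\lam,1)$. On compact sets, the affine and projective distances are comparable.

Write $f^+=(x^+,a^+)$. Choose a row $a^*\neq a^+$ with $a^*x^+=-1$, and a closed disc $W$ centered at $a^*$ which contains neither $0$ nor $a^+$. Let $0\le\varphi\le1$ be smooth, supported in $W$ and equal to $1$ near $a^*$. Choose closed balls $B^\pm\subset\cO$ around $f^\pm$, so small that:
\begin{itemize}
\item they are transverse to each other;
\item $W\cap\cL^+=\emptyset$;
\item for each $x\in\cP^+$, the set $\{b:bx=-1\}$ meets the interior of $\{\varphi=1\}$.
\end{itemize}

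Fix a small $\eps>0$ and an $\eps^2$-Schottky set $S$ at scale $T$, using lemma~\ref{existence}. We keep the conventions of \S\ref{dimension}. Let $n$ be even and put
$$L=e^{t/2},\qquad w=e^{-t},\qquad R=3t/2 .$$
We take the weights $\theta$ from lemma~\ref{horocycle}, with $Z=W\cup\cL^-$.

Let $\om=(s_1,s_2,\dots)$ and $\om'=(s_1',s_2',\dots)$ be independent sequences of independent uniform elements of $S$. Put
$$v=s_1\cdots s_n,\qquad u=s'_{3n/2}\cdots s'_1 .$$
Let $(x,\ell_\om)\in vB^+$ be the limit flag of $\om$. Let $(y,a)\in u^{-1}B^-$ be the limit flag of $s_1'^{-1},s_2'^{-1},\dots$. The law of $x$ is the stationary measure of $S$. The law of $a$ is, after transposition, the stationary measure of $S^t$.

Let $\nu_1$ and $\nu_2$ be the restrictions of these two laws given by theorem~\ref{dim}, for a small constant $c$. Then \eqref{box} holds for $\nu_1$ and every line $\xi\in W$. It holds for $\nu_2$ and the strips $\{\ell:|\ell p|\le w'\}$, for every point $p$ close enough to $E$, because $\cP^-$ is at a positive distance from $E$. In particular, the exceptional rows have $\nu_2$-measure
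$$\lesssim\sum_{y'\in\mathcal V,\ \nm{y'}\le L^{1/2}}\frac{L^{-1/2-c_1}}{\nm{y'}}\ll L^{-c_1}.$$
We remove them from $\nu_2$. For small $\eps$ and large $n$, both $\nu_1$ and $\nu_2$ still have mass at least $1/2$.

Define a measure on $W$ by
$$\int\phi\,d\gm=\frac1L\int\sum_{\lam\in\Lam}\theta(a,\lam)\,\varphi(a\lam)\,\phi(a\lam)\,d\nu_2(a).$$
Its total mass is $\ll1$, by lemma~\ref{horocycle}.

\medskip
\noindent\textbf{Claim 1}: \textit{For $b\in W$ and $w\le r\le1$ we have $\gm(B(b,r))\lesssim r^D$.}

An element $\lam$ which contributes satisfies $\nm\lam\asymp L$ and $\nm{b\lam^{-1}}\ll1+rL$. These conditions are stable under left multiplication by a bounded set, and they define a subset of $H$ of volume $\ll L(1+rL)$. So $\ll L(1+rL)$ elements contribute.

For each of them, the set $\{a:a\lam\in B(b,r)\}$ is an ellipse with semiaxes $\asymp rL$ and $\asymp r/L$. Let $p_0,p_1\in\bR^2$ be unit vectors with $\lam p_1=\nm\lam p_0$. The ellipse lies in the strip $|(a,1)p|\le r/\nm\lam$, where $p=(p_0,-bp_1/\nm\lam)$. This point is at distance $O(1/L)$ from $E$, so \eqref{box} applies to $\nu_2$. Therefore
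$$\gm(B(b,r))\lesssim\frac1L\cdot L(1+rL)\cdot\min\{1,rL\}^{D-1}\,\frac rL .$$
If $rL\ge1$ the right hand side is at most $2r^2$. If $rL\le1$ it is at most $2r^DL^{D-2}$. Since $D\le2$, the claim follows.

\medskip
Fix a smooth $\psi\ge0$ of integral one, supported in $[-1,1]$ and positive at $0$. For any function $\zeta$ on $\bR$ write $\zeta_r(s)=r^{-1}\zeta(s/r)$. Put
$$\Phi(b,x)=\frac{bx+1}{\nm b},\qquad f_r(b)=\int\psi_r\big(\Phi(b,x)\big)\,d\nu_1(x).$$
The next claim says that near incidences occur as often as one expects. Its proof is a Fourier energy estimate of the kind introduced by Falconer \cite{Fa}; see also \cite{Mat}.

\medskip
\noindent\textbf{Claim 2}: \textit{If $\eps$ is small enough, then $\int f_w\,d\gm\gg1$.}

Let $\beta=c_2/(4k+4)$, and choose $J$ so that $r_0=2^Jw$ lies in $[e^{-\beta t},2e^{-\beta t})$. By the choice of $B^+$, we have $\int\varphi f_{r_0}\,db\gg1$. Also $\nm{\varphi f_{r_0}}_{C^k}\ll r_0^{-k-1}\le L^{c_2/2}$. By lemma~\ref{horocycle},
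\begin{equation}\label{low}
\int f_{r_0}\,d\gm\gg1 .
\end{equation}

It remains to estimate $\Delta_r=f_r-f_{2r}$, for $r=2^jw$ with $0\le j<J$. Write $b=e_\alpha/s$, where $e_\alpha=(\cos\alpha,\sin\alpha)$ and $s>0$. Then $(\alpha,s)$ are smooth coordinates near $W$, and $\Phi(b,x)=e_\alpha x+s$. For $i,j\in\{0,1\}$, the function $r^{i+j}\partial_\alpha^i\partial_s^j\Delta_r$ is a sum of at most two terms of the form
$$\tau(\alpha)\int\zeta_r(e_\alpha x+s)\,d\mu(x).$$
Here $\tau$ is bounded, $\mu$ is a signed measure with $|\mu|\le C\nu_1$, and $\zeta$ is one of three fixed smooth compactly supported functions of integral zero.

By \eqref{ball}, $\nu_1$ has bounded $D'$-energy for some $D'=D-C\eps\in(1,2)$. Moreover $|\hat\zeta(s)|^2\ll|s|^{D'-1}$. By Plancherel's theorem in $s$, and polar coordinates, the squared $L^2$ norm of such a term is
$$\ll\int_{\bR^2}|\hat\mu(\xi)|^2\,\frac{|\hat\zeta(r|\xi|)|^2}{|\xi|}\,d\xi
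\ll r^{D'-1}\int_{\bR^2}|\hat\mu(\xi)|^2|\xi|^{D'-2}\,d\xi\lesssim r^{D-1}.$$
Cover $W$ by a grid of coordinate squares $Q$ of side $r$. On each square
$$\sup_Q|\Delta_r|^2\ll r^{-2}\sum_{i,j\in\{0,1\}}\int_Q\big|r^{i+j}\partial_\alpha^i\partial_s^j\Delta_r\big|^2 .$$
Together with claim 1, this gives
$$\int|\Delta_r|^2\,d\gm\lesssim r^D\,r^{-2}\,r^{D-1}=r^{2(\ka-1)} .$$
By the Cauchy--Schwarz inequality, $\sum_r\int|\Delta_r|\,d\gm\lesssim e^{-\beta(\ka-1)t}$. The number $\beta(\ka-1)$ is positive and does not depend on $\eps$. So for small $\eps$ the sum tends to zero, and the claim follows from \eqref{low}.

\medskip
Let $\Pi$ be the following measure on triples $(\om',\lam,\om)$. Start from the product of the law of $\om'$, counting measure on $\Lam$, and the law of $\om$. Restrict it to the triples for which $x$ and $a$ lie in the sets defining $\nu_1$ and $\nu_2$. Then multiply it by the density
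$$L^{-1}\,\theta(a,\lam)\,\varphi(b)\,\psi_w\big(\Phi(b,x)\big),\qquad\text{where }b=a\lam .$$
Under $(\om',\lam,\om)\mapsto(x,b)$, the measure $\Pi$ projects to $\psi_w(\Phi)\,d\nu_1\,d\gm$. So its mass is $\gg1$, by claim 2.

We call a triple \textit{admissible} if it lies in the restricted set and has positive density. We use the same word for the resulting $(u,\lam,v)\in\Ga^3$. An admissible triple satisfies
\begin{equation}\label{admissible}
b\in W,\qquad|bx+1|\ll e^{-t},\qquad\nm{\lam^{\pm1}}\asymp L .
\end{equation}
Let $M(x,b)$ be the number of $g\in\Ga$ such that
$$\nm g\approx\nm{g^{-1}}\lesssim e^t,\qquad d(p(g),x)\lesssim\nm g^{-1},\qquad d(\ell(g),b)\lesssim\nm g^{-1},$$
with constants large enough for the next claim to hold.

\medskip
\noindent\textbf{Claim 3}: \textit{The product $\ga=u\lam v$ of an admissible triple has height $\lesssim e^{3R}$. The number of admissible $(u',\lam',v')$ with the same product is $\lesssim M(x,b)$.}

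Write $\ell=(a,1)$ and $\xi=\ell\lam=(b,1)$. By \eqref{above} and \eqref{admissible}, $\nm{\xi v}\lesssim1$. The transpose of \eqref{above} gives $\nm{up}\lesssim e^R|\ell p|+\nm p$ for every vector $p$. Hence
\begin{equation}\label{size}
\nm\ga\lesssim e^R\nm{\xi v}+\nm{\lam v}\lesssim e^R,\qquad\nm{\ga^{-1}}\lesssim e^RLe^t=e^{2R}.
\end{equation}
This proves the first assertion.

Next we locate a unit vector $z$ with $\nm{\ga z}=\sigma_3(\ga)$. Put $\bar y=(y,1)$. Then $\ell\bar y=0$ and $\nm{u\bar y}\lesssim e^{-R}$. Since $\nm{\ell\lam}\ll1$, \eqref{proper} gives $\nm{\lam^{-1}\bar y}\asymp L$. So the point $q_0=\lam^{-1}\bar y/\nm{\lam^{-1}\bar y}$ lies on the line $\xi$, at distance $O(1/L)$ from $E$. In particular $d(q_0,x)\gg1$.

The lines $\xi$ and $\ell_\om$ are at distance $\gg1$ from each other, and both pass within $O(e^{-t})$ of $x$. Hence $|\ell_\om q_0|\gg1$. As $\nm{\ell_\om v}\lesssim e^{-t}$, we get $\nm{v^{-1}q_0}\approx e^t$. Thus $z_0=v^{-1}q_0/\nm{v^{-1}q_0}$ satisfies
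$$\nm{vz_0}\approx e^{-t},\qquad\nm{\ga z_0}\lesssim e^{-R}L^{-1}e^{-t}=e^{-2R}.$$
So $\sigma_3(\ga)\lesssim e^{-2R}$, and by \eqref{size}, $\sigma_2(\ga)\gtrsim e^R$. It follows that $d(z,z_0)\lesssim e^{-3R}$. Consequently $v\in V(z)$, and $q=vz/\nm{vz}$ is at distance $\lesssim e^{2t-3R}\le e^{-t}$ from $q_0$.

The vector $z$ depends only on $\ga$. So if an admissible $(u',\lam',v')$ has the same product, then $v'\in V(z)$ too. Apply lemma~\ref{coincidence}(2) to $g=vv'^{-1}$, and recall from \eqref{diam} that $d(p(v),x)\lesssim e^{-t}$. We find that $d(p(g),x)\lesssim\nm g^{-1}$, and that the line $\ell(g)$ passes within $\lesssim\nm g^{-1}$ of both $x$ and $q_0$. So does $\xi$, and $d(x,q_0)\gg1$. Hence $d(\ell(g),\xi)\lesssim\nm g^{-1}$. This shows that there are at most $M(x,b)$ possibilities for $v'$.

Given $v'$, the product $u'\lam'$ is determined. Suppose that $u_1\lam_1=u_2\lam_2$, where $u_1,u_2$ are words of length $3n/2$ and $\lam_1,\lam_2\in\Lam$. Put $h=u_1^{-1}u_2\in\Lam$, and let $(p_1,\ell_1)$ be the flag $u_1^{-1}f^-\in B^-$. Then
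$$\nm{\ell_1h}\lesssim e^{-R}\nm{u_2}\lesssim1,\qquad\nm{h^{-1}p_1}\lesssim e^{-R}\nm{u_2^{-1}}\lesssim1 .$$
By \eqref{proper}, $\nm h\lesssim1$. So for each $v'$ there are $\lesssim1$ possibilities for $(u',\lam')$, and the claim follows.

\medskip
\noindent\textbf{Claim 4}: \textit{$\int M(x,b)\,d\Pi\lesssim1$.}

Let $w\le r\le1$. By claim 1, and by \eqref{box} for $\nu_1$, the $\Pi$-measure of the set where $x$ and $b$ lie in two given balls of radius $r$ is
$$\lesssim r^D\cdot w^{-1}\cdot r^{D-1}w=r^{2\ka}.$$
So each $g$ contributes $\lesssim\nm g^{-2\ka}$ to the integral. By \eqref{count}, the number of $g\in\Ga$ with $\nm g\approx\nm{g^{-1}}\approx2^j$ is $\lesssim2^{2\ka j}$. Only $O(t)$ values of $j$ occur, and the claim follows.

\medskip
By claims 2 and 4, a set of admissible triples of $\Pi$-measure $\gg1$ satisfies $M(x,b)\lesssim1$. The words $u$ and $v$ have total length $5n/2$. So by definition~\ref{def schottky}(3), the triples $(\om',\lam,\om)$ which give a fixed $(u,\lam,v)$ have $\Pi$-measure
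$$\ll|S|^{-5n/2}L^{-1}w^{-1}\lesssim e^{-(5\ka-1/2)t}.$$
Thus our set yields $\gtrsim e^{(5\ka-1/2)t}$ different triples $(u,\lam,v)$. By claim 3, their products are $\gtrsim e^{(5\ka-1/2)t}$ different elements of $\Ga$, all of height $\lesssim e^{9t/2}$. Comparing with \eqref{count}, we obtain
$$5\ka-\tfrac12\le\tfrac92\ka+C\eps,$$
that is, $\ka\le1+2C\eps$. For small $\eps$ this contradicts $\ka>1$.
\end{proof}

\section{Proofs of the corollaries}\label{consequences}

\begin{lemma}\label{zariski}
A subgroup of $G$ which contains a lattice of $H$, and preserves neither $E$ nor $\bR e_3$, is Zariski dense.
\end{lemma}
\begin{proof}
By Borel's density theorem, the Lie algebra $\mathfrak l$ of its Zariski closure contains the Lie algebra $\mathfrak h$ of $H$. As an $H$-module,
$$\mathfrak{sl}_3=\mathfrak h\oplus\mathfrak z\oplus\mathfrak n^+\oplus\mathfrak n^-,$$
where $\mathfrak z=\bR\diag(1,1,-2)$ and $\mathfrak n^\pm$ are the two off-diagonal blocks.

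Suppose that $\mathfrak l\cap(\mathfrak n^+\oplus\mathfrak n^-)$ is not one of $0,\mathfrak n^+,\mathfrak n^-$. Then it contains the graph of an $H$-isomorphism from $\mathfrak n^+$ to $\mathfrak n^-$. The bracket of two independent elements of this graph has a nonzero $(3,3)$ entry. So $\mathfrak z\subset\mathfrak l$, and hence $\mathfrak l=\mathfrak{sl}_3$. In the remaining cases, either $E$ is the only $\mathfrak l$-invariant plane or $\bR e_3$ is the only $\mathfrak l$-invariant line. The subgroup normalizes $\mathfrak l$, so it would preserve one of them.
\end{proof}

\begin{proof}[Proof of corollary~\ref{trichotomy}]
By lemma~\ref{zariski}, $\Ga$ is Zariski dense. The Lie algebra of its closure is therefore an ideal, so $\Ga$ is dense or discrete. If it is discrete, it is a lattice by theorem~\ref{main}, and it is arithmetic by Margulis' theorem \cite{Ma}. In that case $H$, being the Zariski closure of any finite index subgroup of $\Lam$, is defined over the field of definition of $\Ga$. So $\Ga\cap H$ is an arithmetic subgroup of $H$, and it contains $\Lam$ with finite index.
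\end{proof}

\begin{proof}[Proof of corollary~\ref{generation}]
The group generated by $\Lam$ and $g$ is discrete, and it is Zariski dense by lemma~\ref{zariski}. By theorem~\ref{main} it is a lattice, so it has finite index in $\Delta$.
\end{proof}

\end{document}
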